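\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mb}{\overline{\mathcal M}}

\title[Curves with a torsion point]{The Kodaira dimension of the moduli space of curves endowed with a torsion point of their Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}
Let $\R_{g,n}$ be the moduli space of pairs $(C,\eta)$, where $C$ is a smooth complex curve of genus $g$ and $\eta$ is a point of order $n$ of its Jacobian. Let $\R_{g,\langle n\rangle}$ be the quotient in which only the subgroup generated by $\eta$ is remembered. Bauer and Catanese \cite{BC} showed that $\R_{3,3}$ is rational, and Bauer and Verra \cite{BV} did the same for $\R_{4,\langle3\rangle}$. The latter paper raises the problem of finding all $(g,n)$ for which these spaces have negative Kodaira dimension, and predicts that there are few.

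Most results in the opposite direction concern very small level. The space $\mathcal M_g$ is of general type for $g\ge24$ \cite{HM,EH2}, the Prym space $\R_{g,2}$ for $g\ge16$ \cite{FL,F}, and $\R_{g,3}$ for $g\ge12$ \cite{CEFS}. Divisors which are special to one genus give some further cases, for instance $\mathcal M_{19}$, $\mathcal M_{20}$ \cite{F} and $\R_{8,3}$ \cite{Br}. Moreover $\R_{11,3}$ has Kodaira dimension at least $19$ \cite{CEFS}. We prove that the bounds $24$, $16$, $12$ are the first three instances of a single inequality.

\begin{mainthm}\label{A}
Let $g\ge4$ and let $p\ge5$ be a prime. If
$$(g+1)(p+1)>48,$$
then $\R_{g,\langle p\rangle}$, and hence $\R_{g,p}$, is of general type.
\end{mainthm}

In genus four this covers every prime $p\ge11$. For arbitrary level we obtain the following.

\begin{mainthm}\label{B}
$\R_{g,n}$ is of general type in each of the ranges
$$g\ge6,\ n\ge7;\qquad g\ge8,\ n\ge5;\qquad g\ge11,\ n\ge4.$$
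Moreover $\R_{7,6}$ and $\R_{9,4}$ have non-negative Kodaira dimension.
\end{mainthm}

\begin{mainthm}\label{C}
$\R_{10,3}$ is of general type.
\end{mainthm}

Together with the results on level three quoted above, this gives a short list in genus at least six.

\begin{maincor}
If $g\ge6$, $n\ge3$ and $\R_{g,n}$ has negative Kodaira dimension, then $(g,n)$ is one of
$$(6,3),(7,3),(9,3),(6,4),(7,4),(8,4),(10,4),(6,5),(7,5),(6,6).$$
\end{maincor}

We do not decide these ten cases. We also do not treat $g\le3$, nor the levels without a prime factor $\ge11$ in genus four and five.

\medskip
The proof has three steps. First, we show that a section of $13\lambda$ with prescribed vanishing along the boundary is a canonical form on every smooth model. This has to be checked, since the extension theorem of Chiodo and Farkas \cite{CF} is limited to $n\le6$, $n\ne5$. We build on their use of dual graphs and on the analysis of automorphisms in \cite{HM}.

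Second, we produce such sections. The cover $\R_{g,n}\to\mathcal M_g$ is unramified along part of the boundary, and there one needs slope less than $13/2$, however large $n$ is. We translate several Brill--Noether loci by multiples of $\eta$, with codimensions adding up to $g+1$, and ask that they meet. The class of the resulting divisor is given by a closed formula (Theorem \ref{class}). With one locus this is the Brill--Noether divisor of \cite{EH2}. With two loci of effective divisors it is the difference divisor of \cite{FL,CEFS}. With $g+1$ theta divisors it has slope $6$, in accordance with Mumford's computation of the self-intersection of the theta divisor \cite{Mu}.

Third, in genus four and five the sections obtained have weight exactly $13$, so bigness needs another argument. It comes from the projective model of an abelian variety isogenous to the Jacobian. In genus four we also use the double six of \cite{BV}.

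Theorem \ref{C} is independent of the rest. The syzygy divisor of \cite{CEFS} does not exist on $\R_{10,3}$, because the general curve has one unexpected syzygy. We show that this syzygy still yields a pseudo-effective class. In genus six, and for Theorem \ref{C}, we rely on facts verified by computer in \cite{CEFS}.

\section{Pluricanonical forms and the boundary}
Throughout, $g\ge4$ and divisor classes are rational classes on stacks. We compactify $\R_{g,n}$ by normalizing $\Mb_g$ in it.

A \emph{form of weight $w$} is a formal root $s^{1/m}$ of a non-zero section $s$ of $mw\lambda$ on $\R_{g,n}$. Its \emph{order} along a boundary divisor is normalized so that the smoothing parameter of the node has order one. Effective divisors on $\Mb_g$ give forms. A \emph{combination} of forms is a product with non-negative rational exponents.

The monodromy of $\eta$ along an oriented vanishing cycle is an element $\tau\in\frac1n\Z/\Z$. It is zero at separating nodes. A boundary divisor over $\Delta_0$ has \emph{type $d$} if $\tau$ has order $d$ there. Define $\nu(d)$ by
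$$\begin{array}{c|ccccccccc}
d&1&2&3&4&5&6&7&8&\ge9\\ \hline
\nu(d)&1&2&3&4&4&6&5&5&6
\end{array}$$

\begin{lemma}\label{graph}
Consider a stable family over a disc, singular exactly over the origin, with a torsion point $\eta$ over the punctured disc. For each node $e$ let $l_e$ be the order of its smoothing parameter and $d_e$ the order of $\tau_e$. Then $\sum l_e/\nu(d_e)\ge1$.
\end{lemma}
\begin{proof}
We may assume all $\tau_e\ne0$. Subdivide each edge $e$ of the dual graph into $l_e$ edges. Then $\tau$ is a flow. By the Picard--Lefschetz formula, the invariance of $\eta$ says that the sum of $\tau$ along every cycle is zero. So the graph has no loops or bridges, and on each $2$-connected block $\tau$ is killed by the number of spanning trees. For a block with $k=2,3,4,5$ edges this number lies in $\{2\}$, $\{3\}$, $\{4,5\}$, $\{5,7,8\}$ respectively. Hence $\nu(d_e)\le k$ on any block with $k$ edges, and one block gives the inequality.
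\end{proof}

The next lemma is the pencil argument of \cite{FP}.

\begin{lemma}\label{pencil}
Let $F$ have weight $w$ and order $c$ along a boundary divisor whose general curve is $C_1\cup_xC_2$. Suppose that $C_1$ moves on a smooth surface in a pencil of irreducible nodal curves, with $x$ as a simple base point. Let $\lambda_B,\delta_B$ be the degrees of $\lambda,\delta_0$ on the pencil. Then $c\ge\bar c\,\delta_B-w\lambda_B$, where $\bar c$ is the mean order of $F$ along the divisors over $\Delta_0$ met by a lift of the pencil.
\end{lemma}
\begin{proof}
The leading coefficient of $F$ is non-zero on the lift. Its remaining zeros have degree $w\lambda_B+c-\bar c\,\delta_B$ times the degree of the lift.
\end{proof}

We use plane cubics, with $(\lambda_B,\delta_B)=(1,12)$, and curves of genus $3\le i\le9$ on K3 surfaces, with $(\lambda_B,\delta_B)=(i+1,6i+18)$.

Let $h$ be an automorphism of a stable curve $C_0$. Write its eigenvalues on the logarithmic cotangent space $H^0(\omega_{C_0}^2)$ as $e^{2\pi ia_j}$ with $0\le a_j<1$, and put $a(h)=\sum a_j$. For smooth curves of genus $\ge2$, \cite[Proposition 3]{HM} says that $h\ne1$ and $a(h)<1$ occur together only for involutions in genus $2$ or $3$. In what follows an elliptic tail may be smooth or nodal.

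\begin{lemma}\label{aut}
Let $h$ have order $N$ and act trivially on every elliptic tail which it preserves. If $a(h)<1$, then $N\in\{1,2,4\}$ and $a(h)\ge1-1/N$.
\end{lemma}
\begin{proof}
As a representation, $H^0(\omega^2_{C_0})$ is the sum of the permutation representation on the nodes and of the spaces $V_Z=H^0(K_Z^2(D_Z))$. Here $Z$ runs through the normalized components and $D_Z$ is the preimage of the nodes. An orbit of $r$ nodes contributes $(r-1)/2$ to $a(h)$. So $h$ moves at most one pair of nodes.

A component $Z$ which is moved contributes at least $\frac12\dim V_Z$. If no node is moved, then $C_0=Z\cup hZ$, and $g\ge4$ forces $\dim V_Z\ge2$, which is impossible. So a component can be moved only if two nodes are exchanged and $V_Z=0$. In particular no elliptic tail is moved.

Suppose that $h$ preserves $Z$ and has order $\ge3$ on it. Then $Z$ has genus $\le1$. The orbits in $D_Z$ have length $1$, $2$ or $4$. Length $4$ would give the eigenvalue $-1$ both on the nodes and on $V_Z$. Hence $h^2$ fixes $D_Z$ pointwise. It follows that $Z$ is elliptic, $\deg D_Z\ge2$, and $h$ multiplies $dz$ by a root of unity $\zeta$ of order $3$, $4$ or $6$. The eigenvalues on $V_Z$ include $\zeta^2$. They also include $-\zeta$ if $D_Z$ has an orbit of length two, and $\zeta$ otherwise. In order $6$ there is such an orbit and in order $3$ there is none. In both cases we find two conjugate eigenvalues, so $a(h)\ge1$. Therefore $\zeta=\pm i$ and $a(h)\ge3/4$.

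Thus either all eigenvalues are $\pm1$, or they are fourth roots of unity and $a(h)\ge3/4$. It remains to see that a power of $h$ acting trivially on $H^0(\omega^2_{C_0})$ is the identity. Such a power fixes all nodes, hence preserves all components, and $|\omega_{C_0}^2|$ embeds each component other than an elliptic tail.
\end{proof}

By Mumford's isomorphism $K_{\Mb_g}+\delta=13\lambda-\delta$, a form of weight $13$ is a root of a rational pluricanonical form.

\begin{proposition}\label{ext}
Let $F$ be a form of weight $13$ on $\R_{g,n}$ whose order is
\begin{itemize}
\item[(a)] at least $2$ along all divisors over $\Delta_i$, $i\ge1$;
\item[(b)] at least $1+1/\nu(d)$ along all divisors of type $d$, for all $d$.
\end{itemize}
Then $F$ is regular on any smooth projective model of $\R_{g,n}$. The same holds for $\R_{g,\langle p\rangle}$, where $n=p\ge5$ is prime, provided that $F$ is invariant under $(\Z/p)^*$ and its order is
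\begin{itemize}
\item[(c)] at least $5$ along the divisor where $\eta$ is trivial outside an elliptic tail.
\end{itemize}
If a form of weight $w<13$ has these properties, then the space in question is of general type.
\end{proposition}
\begin{proof}
The last assertion follows from the others, because $\lambda$ is big on $\Mb_g$.

Let $X$ be a smooth model mapping to $\Mb_g$, and let $E\subset X$ be a prime divisor. Near a general point of $E$, adjoin a root $z$ of its equation, of the least order $N$ for which we get a family of stable curves. The substitution $z\mapsto e^{2\pi i/N}z$ induces an automorphism $h$ of order $N$ of the limit curve $C_0$. Let $t_e$ be the smoothing parameters, put $m_e=\ord_z(t_e)/N$, and let $c_e$ be the order of $F$ along $t_e=0$.

A logarithmic one-form with eigenvalue $e^{2\pi ia_j}$ pulls back to a logarithmic form divisible by $z^{Na_j}$. So the canonical form $F$ has order at least $A-1$ along $E$, where
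\begin{equation}\label{order}
A=a(h)+\sum_e(c_e-1)m_e.
\end{equation}
If $C_0$ is smooth, then either $h=1$ and $F$ is clearly regular, or $a(h)\ge1$. Let $C_0$ be singular. We show that $A\ge1$.

After the base change the monodromy is unipotent, so it fixes $\eta$ also in the case of $\R_{g,\langle p\rangle}$. Lemma \ref{graph} gives $\sum(c_e-1)m_e\ge1/N$. Let $h'$ be the identity on the $h$-invariant elliptic tails and equal to $h$ elsewhere. We may assume $a(h')<1$. If $h=h'$, we conclude by Lemma \ref{aut}.

Otherwise $h$ acts on some tail, multiplying its differential by $e^{2\pi i\rho}$ with $0<\rho<1$. This tail contributes the fractional part $\{2\rho\}$ to $a(h)$. Its separating node $e$ contributes at least $m_e$ to the sum in \eqref{order}. If $h'$ has order $N'\in\{2,4\}$, then $m_e\in\rho+\frac1{N'}\Z$. Checking the seven values of $\rho$ gives $\{2\rho\}+m_e\ge1/N'$, and Lemma \ref{aut} applies again.

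If $h'=1$, then $m_e\ge\rho$. Now $\{2\rho\}+\rho$ is always at least $1/2$, and it is at least $1$ unless $\rho\in\{\frac12,\frac14,\frac16\}$. We are left with one tail and these three values.

Suppose that the tail is nodal, so $N=2$. At its own node $f$ the number $m_f$ is an integer and $2m_f\tau_f=0$. Hence $f$ contributes at least $m_f/\nu(d_f)\ge m_f/d_f\ge1/2$, and $A\ge1$.

Suppose that the tail is smooth. It suffices to show $c_e\ge5$. A power of the monodromy is $-1$ on the cohomology of the tail, while the monodromy is unipotent on the complementary summand. For $\R_{g,n}$ this forces $\eta$ to have order $\le2$ on the tail. For $\R_{g,\langle p\rangle}$ it forces $\eta$ to be trivial on the tail or outside it. The last case is (c). In the others Lemma \ref{pencil} gives $c_e\ge12\cdot\frac32-13=5$.
\end{proof}

\begin{lemma}\label{condc}
If $g\le11$, then \textup{(c)} follows from \textup{(b)}.
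\end{lemma}
\begin{proof}
Let $c$ be the order in (c). When the component of genus $g-1$ degenerates, we only meet divisors of type $1$. For $g\le10$ Lemma \ref{pencil} gives $c\ge2(6g+12)-13g\ge14$.

For $g=11$, the leading coefficient of $F$ defines an effective divisor of class $13\lambda+c\psi-2\delta_0$ on the irreducible part of $\Mb_{10,1}$. Let $m$ be its multiplicity along the K3 divisor, whose class is $7\lambda-\delta_0$ \cite{FP}. The K3 pencils sweep out that divisor, so $c\ge13-m$. Next intersect the effective class $(13-7m)\lambda+c\psi$ with the nef class $\psi$, over a general complete curve in $\mathcal M_{10}$. We get $18(13-7m)+12c\ge0$. If $c<5$, then $m<3$ and $c>10$, a contradiction.
\end{proof}

\section{Jacobi forms and torsion points}
Let $\mathcal J$ be the universal Jacobian of line bundles of multidegree zero, over the stable curves which are irreducible or of compact type. For a family $\alpha$ of such bundles put $\Theta(\alpha)=-\frac12\pi_*(c_1(\alpha)^2)$. This is quadratic in $\alpha$ and restricts to the principal polarization on each Jacobian. Normalize $\alpha$ by $\pi_*(c_1(\alpha)c_1(\omega))=0$. For non-trivial $\alpha$ and $r\ge1$, Riemann--Roch gives
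\begin{equation}\label{grr}
c_1(\pi_*(\omega^r\otimes\alpha))=\lambda+\tbinom r2(12\lambda-\delta)-\Theta(\alpha).
\end{equation}

\begin{definition}
A \emph{Jacobi form} is an effective $\mathbb Q$-divisor on a fibre power $\mathcal J^k$, of class
$$w\lambda-b\delta_0-\sum_{i\ge1}b_i\delta_i+\sum_{j<l}m_{jl}\,\Theta(\alpha_j\alpha_l^{-1}),\qquad m_{jl}\ge0.$$
Its \emph{invariants} are $(w,b,\mu)$, where $\mu=\sum m_{jl}$ is the \emph{index}. Its \emph{slope} is $w/b$.
\end{definition}

Substitute $\alpha_j=\eta^{a_j}$. Since $\Theta$ is trivial on torsion sections in compact type, we get either zero or a form of weight $w$ with order $\ge b_i$ over $\Delta_i$. Put $P(t)=\frac12\{t\}(1-\{t\})$.

\begin{lemma}\label{cusp}
Over $\Delta_0$ this form has order at least $b-\sum m_{jl}P((a_j-a_l)\tau)$. Over $\Delta_1$ it has order at least $12b-w-\mu$.
\end{lemma}
\begin{proof}
Near a general point of $\Delta_0$ choose a period matrix $\Omega$ such that $q=e^{2\pi i\Omega_{11}}$ is the smoothing parameter. After taking a multiple, the Jacobi form is a theta function $\sum_{r\in\Z^k}f_r\zeta^r$. Here $\zeta_j$ is the exponential of the first coordinate of $\alpha_j$, and $\ord_qf_r\ge b$. Put $Q(v)=\frac12\sum m_{jl}(v_j-v_l)^2$. Quasi-periodicity gives
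$$\ord_qf_r+r\cdot v+Q(v)\ge b\qquad\text{for all } r,v\in\Z^k.$$
The order of our form is at least the minimum over $r$ of the left hand side at $v=u:=(a_1\tau,\dots,a_k\tau)$. Apply the inequality to $v_j=\lfloor u_j+s\rfloor$ and integrate over $s\in[0,1]$. The mean of $v$ is $u$, and the mean of $Q(v)$ is $Q(u)+\sum m_{jl}P(u_j-u_l)$. This proves the first claim.

The sum of $P(t_1)-\frac1{12}$ over all $(t_1,t_2)\in(\frac1d\Z/\Z)^2$ is $-\frac1{12}$ for every $d$. So $P(t_1)$ has mean $\frac1{12}$ over the points of exact order $d>1$. Lemma \ref{pencil} therefore applies to plane cubics with $\bar c\ge b-\mu/12$.
\end{proof}

Let $H\subset\langle\eta\rangle$ have order $m\ge k$. To \emph{spread} a Jacobi form over $H$ is to take the geometric mean of its values at all $k$-tuples of distinct elements of $H$, assuming that they are non-zero. The result is invariant under $(\Z/n)^*$. If the monodromy of $H$ along the vanishing cycle has order $d$, then Lemma \ref{cusp} bounds the order from below by
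\begin{equation}\label{spread}
b-\mu R_m(d),\qquad R_m(d)=\frac m{m-1}\cdot\frac{1-d^{-2}}{12}.
\end{equation}
In particular $R_p(p)=(p+1)/12p$. So for $b=2$ and $m=n=p$, condition (b) holds, and is strict in type $p$, as soon as
\begin{equation}\label{prime}
\mu<\tfrac{15}2\ \ (p=5),\qquad \mu<\tfrac{42}5\ \ (p=7),\qquad \mu<\tfrac{55}6\ \ (p\ge11).
\end{equation}

\begin{lemma}\label{torsion}
Let $D\equiv m\Theta$ be an effective divisor on a Jacobian of dimension $g$. If $D$ contains all points of order $n$, then $n^2\prod_{\ell\mid n}(1-\ell^{-2g})\le mg$, the product being over primes.
\end{lemma}
\begin{proof}
The divisor $[n]_*D\equiv mn^{2g-2}\Theta$ has multiplicity at least $n^{2g}\prod(1-\ell^{-2g})$ at the origin. By \cite[Proposition 3.5]{EL}, a divisor of class $k\Theta$ has no point of multiplicity greater than $kg$.
\end{proof}

\section{Twisted Brill--Noether divisors}
Fix integers $e\ge0$ and $r_1,\dots,r_k\ge1$ such that the numbers $n_j=r_j(r_j+e)$ add up to $g+1$. We study the $(C,\alpha_1,\dots,\alpha_k)$ for which there is a line bundle $L$ with
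\begin{equation}\label{bn}
\deg L=g-1-e,\qquad h^0(L\otimes\alpha_j)\ge r_j\quad(j=1,\dots,k).
\end{equation}
Put
$$\Sigma=\sum_j\binom{n_j}2,\qquad M=\binom{g+1}2-\Sigma,\qquad x=\frac{2g\Sigma-(g+1)e^2}{2(g-1)(g-2)}.$$

\begin{theorem}\label{class}
Condition \eqref{bn} defines a Jacobi form $T=T(e;r_1,\dots,r_k)$ with $m_{jl}=n_jn_l$ and
$$(w,b,\mu)=M\Bigl(1,\frac16,1\Bigr)+x\Bigl(g+3,\frac{g+1}6,0\Bigr),\qquad b_i\ge x\,i(g-i).$$
Its value at any $k$ distinct elements of $\langle\eta\rangle$ is a non-zero form on $\R_{g,n}$.
\end{theorem}

A \emph{flag curve} consists of a stable $g$-pointed rational curve and of $g$ elliptic tails attached to it.

\begin{lemma}\label{flag}
A flag curve with bundles $\alpha_j$ which are pairwise distinct on each tail is not a limit of smooth curves satisfying \eqref{bn}.
\end{lemma}
\begin{proof}
Otherwise we get, for each $j$, a limit linear series of degree $d=g-1-e$ and Brill--Noether number $g-n_j$. By \cite{EH1}, this number is at least the sum of the adjusted Brill--Noether numbers of the aspects, and these are non-negative. On a tail $(E,y)$ the adjusted number is at least $1$, unless $L_E\otimes\alpha_j\cong\mathcal O_E(dy)$. Here $L_E$ is the $E$-aspect of $L$, which does not depend on $j$. So the exception occurs on at least $n_j$ tails. On each tail it occurs for at most one $j$. This contradicts $\sum n_j=g+1$.
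\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The last assertion follows from Lemma \ref{flag}, by taking $\eta$ of order $n$ on each tail.

\smallskip\noindent\emph{(1) Effectivity.}
Work over the smooth stack of integral curves with at most nodes and cusps. Allow $L$ to be a torsion free sheaf, and push forward to $\mathcal J^k$ the product of the $k$ localized Porteous classes. This gives a divisor supported where \eqref{bn} has a solution.

To compute one of its coefficients, restrict to a general transversal disc. The coefficient is the intersection number of the zero section with a cone, lying over the central fibre, in $\bigoplus A_j^*\otimes B_j$. Here $A_j=H^0(L\alpha_j(D))$ and $B_j=L\alpha_j(D)|_D$, for a reduced divisor $D$ of large degree in the smooth locus. With the usual normalization, $B_j$ is a sum of numerically trivial line bundles. On a smooth curve $A_j^*$ is ample \cite[VII.2]{ACGH}. On a one-nodal curve it is nef: after pull-back to the $\mathbb P^1$-bundle of step (3), $A_j$ is a subbundle of the corresponding bundle for the normalization. So the coefficient is non-negative by \cite[Theorem 8.2.1]{La}.

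\smallskip\noindent\emph{(2) The index.}
On a fixed Jacobian the $j$-th Porteous class is $\beta_j\theta^{n_j}$ with $\beta_j>0$. The push-forward along $z$ of $\prod_{a=0}^g\theta(z+z_a)$ is $(g-1)!\sum_{a<a'}\theta(z_a-z_{a'})$. So our divisor has fibre class $\beta\sum n_jn_l\Theta(\alpha_j\alpha_l^{-1})$, where $\beta=(g-1)!\prod\beta_j$. Define $T$ by dividing it by $\beta$.

The universal Jacobian has no non-torsion rational section, and the rational Picard group of the base is generated by $\lambda$ and $\delta_0$ \cite{AC}. By the see-saw principle $T$ has a class of the required shape. We can compute $w\lambda-b\delta_0$ by putting all $\alpha_j=\mathcal O$ in the Porteous classes.

\smallskip\noindent\emph{(3) Two test curves.}
Fix a smooth curve $C'$ of genus $g-1$. Identify two points $y_1,y_2$, producing a cusp when they coincide. Let $\Delta$ be the diagonal of $C'\times C'$ and $K_1,K_2$ the two canonical classes. The dualizing sheaf pulls back to $K_{C'}(y_1+y_2)$, so $\lambda=\Delta$ and $\kappa=K_1+K_2+2\Delta$. Thus $\delta_0=10\Delta-K_1-K_2$. The class $w\lambda-b\delta_0$ has degree $(2g-4)(12b-w)$ on $\Delta$ and degree $w+(2g-14)b$ on $C'\times\{y_2\}$.

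The compactified Jacobian is the birational image of a $\mathbb P^1$-bundle over $\mathrm{Pic}^{g-1-e}(C')$. This bundle parametrizes one-dimensional quotients of $L'|_{y_1+y_2}$, and $L$ is the kernel of the map from $L'$ to the quotient. Let $q$ be the class of the universal quotient. The power sums of the Chern roots of $-R\Gamma(L)$ are $\theta+q,q^2,q^3,\dots$.

The $j$-th Porteous class is the Schur function of the rectangle with $r_j+e$ rows and $r_j$ columns. The product of these classes corresponds to an induced character $\chi$ of $\mathfrak S_{g+1}$, with $\chi(1)=\beta g(g+1)$. Therefore it equals
$$\sum_if_i\,q^i\frac{\theta^{g+1-i}}{(g+1-i)!},\qquad f_i=\frac1{i!}\sum_{\sigma\in\mathfrak S_i}\chi(\sigma).$$
On the representation of a diagram with $n_j$ boxes, of contents $c$, the sum of all transpositions acts by $\sum c$. The sum of all $3$-cycles acts by $\sum c^2-\binom{n_j}2$. For our rectangle these numbers are $-n_je/2$ and $n_j(e^2-n_j+1)/3$. Hence
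$$f_2=\frac{\chi(1)}2\Bigl(1-\frac eg\Bigr),\qquad
f_3=\frac{\chi(1)}6\Bigl(1-\frac{3e}g+\frac{2(g+1)e^2-4\Sigma}{(g+1)g(g-1)}\Bigr).$$

The push-forward of $q^i$ is the complete symmetric function of degree $i-1$ in the Chern roots of $L'|_{y_1+y_2}$. Let $\xi$ be the class of the Poincar\'e bundle, normalized at a point, so that $\xi^2=-2[\mathrm{pt}]\theta$ and $\xi^3=0$. The roots are $\xi,\xi+K_{C'}$ on the first test curve, and $\xi,-[\mathrm{pt}]$ on the second. The two degrees of $\beta T$ are therefore
$$(4g-6-2e)f_2-6(g-1)f_3\qquad\text{and}\qquad(g-2-e)f_2-2(g-1)f_3.$$
Substituting, we find
\begin{align*}
(2g-4)(12b-w)&=g(g+1)(g-2)-(g+1)e^2+4\Sigma,\\
6\bigl(w+(2g-14)b\bigr)&=g(g+1)(g-4)-(g+1)e^2+8\Sigma.
\end{align*}
The solution is the pair $(w,b)$ of the statement.

\smallskip\noindent\emph{(4) Separating nodes.}
Take the closure of $T$ over compact type. By Lemma \ref{flag} it misses the family of flag curves over $\Mb_{0,g}$ with fixed tails and fixed, pairwise distinct $\alpha_j$. The classes $\lambda$, $\delta_0$ and $\Theta$ vanish on this family. As in \cite[\S3]{EH2}, it follows that $b_i=b_1\,i(g-i)/(g-1)$.

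Now evaluate $T$ at distinct torsion points of prime order. By Lemma \ref{flag} again, the resulting form has order exactly $b_1$ along some divisor over $\Delta_1$. Lemma \ref{cusp} gives $b_1\ge12b-w-M=x(g-1)$.
\end{proof}

We write $T_0$ for $T(0;1,\dots,1)$ divided by $\binom{g+1}2$. It has $g+1$ arguments, invariants $(1,\frac16,1)$, and $b_i\ge0$.

In general $T$ has slope less than $13/2$ if and only if $(23-g)x<M$. This holds for $U=T(\frac{g-1}2;1,1)$ in odd genus $g\ge11$, since then $x/M=1/(2g-4)$. It also holds in the following cases.
\begin{equation}\label{table}
\begin{array}{c|c|l|c|c}
g&e&r_1,\dots,r_k&M&x\\ \hline
7&1&1,1,1,1&24&4/5\\
8&2&1,1,1&27&9/7\\
9&1&1,1,1,1,1&40&5/7\\
10&0&2,2,1,1,1&43&5/3\\
12&0&2,2,2,1&60&108/55\\
14&4&1,1,1&75&25/13\\
16&0&3,2,2&88&128/35\\
18&0&3,3,1&99&81/17\\
20&6&1,1,1&147&49/19\\
22&0&3,3,2,1&175&143/35
\end{array}
\end{equation}
Call the form so chosen $T_g$, for $7\le g\le23$. It has at most five arguments, and at most four if $g\ge11$.

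\section{Curves of genus at least six}
A finite cover of a variety of general type is of general type. So we may assume $g\le23$, and we may replace $n$ by a divisor.

\begin{proposition}\label{comb}
For $6\le g\le23$ there is a combination of Jacobi forms with $w=13$ and $b=2$, whose values have order $>2$ over all $\Delta_i$, $i\ge1$, and whose index is
$$\begin{array}{c|cccccc}
g&6,\,7&8&9&10&11&\ge12\\ \hline
\mu&8&15/2&7&<13/2&6&<6
\end{array}$$
An arbitrarily small change of the exponents gives $w<13$ and $b=2$.
\end{proposition}
\begin{proof}
Let $g=6$. The determinant $Z$ of
$$\Sym^2H^0(\omega\alpha)\to H^0(\omega^2\alpha^2)$$
has invariants $(7,1,2)$ by \eqref{grr}. It is non-zero for a general curve with $\alpha$ of order $2$ or $3$: this is the genus six case of the Prym--Green conjecture, verified in \cite{CEFS}. By Lemma \ref{torsion} the same holds for every order $\ge4$. Its order over $\Delta_1$ is at least $3$ by Lemma \ref{cusp}. Over $\Delta_2$ and $\Delta_3$, products of sections supported on different components give a kernel of dimension $(i-1)(5-i)\ge3$, so $b_i\ge4$. We take $Z+6T_0$.

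For $g\ge7$ we combine $T_g$ with a divisor $D$ on $\Mb_g$, of slope $s$, chosen as follows.
\begin{itemize}
\item If $g+1$ is composite, $D$ is a Brill--Noether divisor, with $s=6+\frac{12}{g+1}$ \cite{EH2}.
\item If $g=10$, $D$ is the K3 divisor, with $s=7$ \cite{FP}.
\item If $g=12,16,18,22$, $D$ is the Petri divisor, with $s=6+\frac{14g+4}{g(g+2)}$ \cite{EH2}.
\end{itemize}
These divisors have $\frac{13}2\le s<8$ and $b_i\ge12b-w$. So both $D$ and $T_g$ satisfy $b_i>2(w-6b)$. Their combination with $w=13$ and $b=2$ therefore has $b_i>2$.

The linear function
$$\Lambda=(g+1)w-(6g+18)b+2\mu$$
vanishes on every $T$, by Theorem \ref{class}. If $D$ contributes $b'\le2$ to $b$, we get
$$\mu=\frac{23-g}2+\frac{b'}2\bigl((g+1)s-6g-18\bigr).$$
The last bracket is $0$, $-1$, and less than $2$ in the three cases. This gives the table, except for $g=12$. There the two slopes are $615/98$ and $295/42$, so $b'=3/5$ and $\mu=165/28<6$.

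To lower the weight, increase the share of $T_0$ or of $T_g$.
\end{proof}

The number $48$ arises here. With $\mu=(23-g)/2$, the inequality $2-\mu R_p(p)>1+1/p$ is equivalent to $(g+1)(p+1)>48$.

\begin{proof}[Proof of Theorem \ref{A} for $g\ge6$]
Spread the combination of weight $w<13$ over $\langle\eta\rangle$. Condition (a) holds, and (b) follows from \eqref{prime} unless $(g,p)=(8,5)$. Condition (c) follows from Lemma \ref{condc} if $g\le11$. If $g\ge12$ it follows from Lemma \ref{cusp}, since $24-w-\mu>5$.

For $(8,5)$ we have equality in \eqref{prime}. Let $E_C$ be the rank two Mukai bundle. By \cite{Br}, the condition $H^0(E_C\otimes\eta)\ne0$ defines a form of weight $14$ and of order at least $2-2P(\tau)$ over $\Delta_0$. It thus behaves as a Jacobi form with invariants $(14,2,2)$, and has $\Lambda=-2$. Include it with a small exponent $\epsilon$ and readjust the other two exponents. The index drops to $\frac{15}2-\epsilon$, while (a) persists. We can now lower the weight and apply Proposition \ref{ext}.
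\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For the first assertion it remains to treat $n=8,9,10,12,15,25$ if $g=6,7$; $n=6,8,9$ if $g\ge8$; and $n=4$ if $g\ge11$. Write $2-I(d)$ for our bound on the order in type $d$. It suffices to find a combination as in Proposition \ref{comb} with
$$I(2)<\tfrac12,\quad I(3)<\tfrac23,\quad I(4),I(5)<\tfrac34,\quad I(d)<\tfrac45\ \ (d\ge6).$$
Spreading over $\langle\eta\rangle$ achieves this for $g\ge10$ and $n=6,8,9$. It also does for $g\ge12$ and $n=4$.

In the other cases we spread a part of index $\mu_1$ over $\langle\eta\rangle$, and a part of index $\mu_2$ over the subgroup of order $m$. Then
$$I(d)=\mu_1R_n(d)+\mu_2R_m\bigl(d/\gcd(d,n/m)\bigr).$$
The two parts are multiples of the following forms.
$$\begin{array}{c|ccccc}
g&6&7&8&9&11\\ \hline
\text{forms}&T_0,\,Z&T_7,\,U&T_8,\,T_8&T_9,\,U&U,\,U\\
\mu_1,\mu_2&6,\,2&6,\,2&6,\,3/2&6,\,1&5,\,1
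\end{array}$$
For $g=7,8,9,11$ the total value of $x$ is $\frac25$, $\frac5{14}$, $\frac5{28}$, $\frac13$. Adding a positive multiple of the Brill--Noether divisor raises it to $\frac12$, which gives $w=13$, $b=2$ and $b_i>2$. Since $I$ increases with $\mu_2$, the next table covers everything except $(g,n)=(8,6)$.
$$\begin{array}{cc|c|ccccc}
n&m&\mu_1,\mu_2&I(2)&I(3)&I(4)&I(5)&\max_{d\ge6}I(d)\\ \hline
8&4&6,2&3/7&&59/84&&37/48\\
9&3&6,2&&1/2&&&7/9\\
10&5&6,2&5/12&&&11/15&3/4\\
12&6&6,2&9/22&328/495&291/440&&53/72\\
15&5&6,2&&10/21&&5/7&11/15\\
25&5&6,2&&&&1/2&18/25\\
6&3&6,1&9/20&29/45&&&25/36\\
4&2&5,1&5/12&&31/48&&
\end{array}$$
For $(8,6)$, evaluate three quarters of the $T_8$ part at $(\mathcal O,\eta,\eta^3)$ and one quarter at $(\mathcal O,\eta^2,\eta^4)$. Lemma \ref{cusp} gives $I(2)=\frac{15}{32}$, $I(3)=\frac58$ and $I(6)=\frac{25}{32}$.

For $(9,4)$, spread $U$ with indices $6$ and $1$ over the subgroups of orders $4$ and $2$. Then $x=\frac12$, $I(2)=\frac12$ and $I(4)=\frac34$. For $(7,6)$, spread $T_7$ with index $5$ over $\langle\eta\rangle$, and $U$ with indices $2$ and $1$ over the subgroups of orders $3$ and $2$. Then $x=\frac7{15}$, which we raise to $\frac12$ as before, and $I(2),I(3),I(6)$ equal $\frac12,\frac23,\frac56$. In both cases Proposition \ref{ext} gives a non-zero pluricanonical form.
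\end{proof}

\section{Curves of genus four and five}
In this section $g\in\{4,5\}$ and $p\ge11$ is prime.

\begin{lemma}\label{four}
In genus four, the determinant $Z'$ of
$$H^0(\omega\alpha_1)\otimes H^0(\omega\alpha_2)\to H^0(\omega^2\alpha_1\alpha_2)$$
is a Jacobi form with invariants $(7,1,3)$ and $b_1,b_2\ge2$. It is non-zero at $(\eta,\eta^{-1})$.
\end{lemma}
\begin{proof}
By \eqref{grr} and the parallelogram law its class is
$$7\lambda-\delta+\Theta(\alpha_1)+\Theta(\alpha_2)+\Theta(\alpha_1\alpha_2^{-1}).$$
It vanishes over $\Delta_1$, because $\omega\alpha_1$ has a base point on the tail. It vanishes over $\Delta_2$, because sections supported on different components have product zero. So $b_1,b_2\ge2$.

On the locus $\alpha_2=\alpha_1^{-1}$ its fibre class is $6\Theta$. By Lemma \ref{torsion} it is enough to find one point of this locus where $Z'\ne0$. We use the geometry of \cite[\S2]{BV}. Let $S$ be a smooth cubic surface, and let $L,\hat L$ define the two contractions to $\mathbb P^2$ given by a double six. Then $L+\hat L=-2K_S$ and $L\cdot\hat L=5$. On a smooth $C\in|-2K_S|$ they cut out the complete series $|\omega\alpha^{\pm1}|$, for some $\alpha\ne\mathcal O$.

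We claim that $H^0(L)\otimes H^0(\hat L)\to H^0(-2K_S)$ is injective. Recall that $|\hat L|$ consists of the plane quintics which are double at the six points blown up. A tensor of rank two in the kernel would give a quartic through the six points which is double at five of them. But a quartic double at five of the points is a double conic, and misses the sixth. A tensor of rank three would map $S$ to a divisor in the flag threefold, birational to both planes. That divisor would have bidegree $(1,1)$, giving $L\cdot\hat L=2$. This proves the claim.

The image is thus a hyperplane in $H^0(-2K_S)$. Any smooth $C$ whose equation lies outside it has $Z'\ne0$.
\end{proof}

Let $\Phi$ be $T_0$ spread over $\langle\eta\rangle$. For $g=4$ let $F$ be the product of $\Phi^6$ and of the geometric mean of the $Z'(\eta^a,\eta^{-a})$, $a\ne0$. For $g=5$ let $F$ be the product of $\Phi^9$ and of the square root of the form defining the trigonal divisor, whose class is $8\lambda-\delta_0-4\delta_1-6\delta_2$.

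In both cases $(w,b,\mu)=(13,2,9)$ and $b_i\ge2$. By \eqref{prime}, Lemma \ref{condc} and Proposition \ref{ext}, $F$ defines an effective canonical $\mathbb Q$-divisor on a smooth model of $\R_{g,\langle p\rangle}$. We have to show that it is big.

Fix a theta characteristic $\varepsilon$, and consider the theta functions $s_j=\theta[\varepsilon+j\eta]$, $j\in\Z/p$. They are sections of one line bundle on an \'etale cyclic cover $\tilde J$ of the Jacobian, of degree $p$. They define a map $\varphi:\tilde J\dashrightarrow\mathbb P^{p-1}$, whose image is canonical up to a fixed finite group of monomial matrices. For general abelian varieties such maps were studied in \cite{DHS}. We need the case of Jacobians.

\begin{lemma}\label{birational}
For general $(C,\eta)$, $\varphi$ is a finite morphism, birational onto its image.
\end{lemma}
\begin{proof}
Both conditions are open. So we may specialize to a product of very general elliptic curves $E_i=\mathbb C/(\Z+\Z\Omega_i)$, with $\eta_i=\Omega_i/p$. Then $s_j=\prod_i\vartheta_{i,j}(z_i)$, where $\vartheta_{i,j}$ has one simple zero, at $-j\eta_i$. Each coordinate $z_i$ annihilates at most one $s_j$. So $\varphi$ is a morphism, and it is finite by ampleness.

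The scheme $s_1=\dots=s_{g-1}=0$ is a generically reduced union of $g!$ curves. Each is given by an index $i$ and a bijection $a:\{1,\dots,g\}\setminus\{i\}\to\{1,\dots,g-1\}$. It is a cyclic cover $\tilde E_i$ of $E_i$, and $\varphi$ restricts to
$$(c_j\vartheta_{i,j})_{g\le j\le p},\qquad c_j=\prod_{l\ne i}\vartheta_{l,j}(-a_l\eta_l)\ne0.$$
It suffices to show that these maps are birational onto distinct curves. Indeed, some fibre of $\varphi$ is then one reduced point.

The covering group acts faithfully on the image. The map induced on the quotients, with source $E_i$, is totally ramified at the points $-j\eta_i$, $g\le j\le p$. There are at least five of them, so this map has degree one by Hurwitz's formula.

Curves with different $i$ are not isomorphic. Suppose that $a\ne a'$ give the same image. Then the diagonal matrix $(c_j/c_j')$ preserves a non-degenerate curve of geometric genus one, and has finite order. So $c_gc'_{g+1}/c'_gc_{g+1}$ is a root of unity, and hence independent of the $\Omega_l$. Up to a term independent of $j$, the order of $\vartheta_{l,j}(-a_l\eta_l)$ in $e^{2\pi i\Omega_l}$ is $\frac12(\frac{j-a_l}p-\frac12)^2$. The ratio therefore has order $(a_l-a'_l)/p^2$. This is non-zero for some $l$, a contradiction.
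\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for $g=4,5$]
By Lemma \ref{birational}, $\tilde J$ is the normalization of $\varphi(\tilde J)$. By the Torelli theorem, the Chow point of $\varphi(\tilde J)$ is then a generically finite function of $(C,\eta)$. Normalize the Chow form to have value one on the linear space $s_0=\dots=s_g=0$. Taking invariants of its coefficients, we get $3g-3$ algebraically independent rational functions on $\R_{g,p}$.

Remove from $\overline{\R}_{g,p}$ the divisors of type $p$. Remove also all divisors along which $\Phi$ has more than its guaranteed order, which is $\frac16$ in type $1$ and zero in compact type. Call the complement $V$.

Over irreducible curves, and in compact type, $T_0$ is proportional to the push-forward of an intersection of $g+1$ relatively ample theta divisors. So it passes through every point where they meet. At the general point of any divisor of $V$, the $s_j$ extend to the compactified family after a common rescaling, since $\tau=0$. By what we just said, $s_0,\dots,s_g$ have no common zero there. Our functions are therefore regular in codimension one on $V$, hence on all of $V$.

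Now let $E$ be a prime divisor, on a smooth model, whose centre is outside $V$. Condition (b) is strict in type $p$, and $\Phi$ has additional vanishing along the other divisors removed. So the estimate \eqref{order} shows that $F$ vanishes along $E$. Thus, after a generically finite pull-back, there are $3g-3$ independent functions with poles only along the divisor of $F$. This divisor is big.
\end{proof}

\section{Level three curves of genus ten}
We work on the smooth stack of twisted level three curves of \cite{CEFS}. Let $\rho$ be the class of the divisor of type $3$, so that $\delta_0=\delta_0'+\delta_0''+3\rho$. We need the following facts.
\begin{itemize}
\item[(i)] The canonical class is $13\lambda-2\delta_0+2\rho$, minus the separating boundary classes with coefficients $\le3$. If it is big, then $\R_{10,3}$ is of general type \cite{CEFS,CF}.
\item[(ii)] For general $(C,\eta)$ the Koszul group $K_{4,1}(C;\eta,K_C\otimes\eta)$ has dimension one. This is an exceptional case of Conjecture B of \cite{CEFS}, verified there.
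\item[(iii)] On irreducible curves the Prym--Green class $\frac{33}5\lambda-\delta_0+\frac23\rho$ is effective \cite{CEFS}.
\item[(iv)] The K3 divisor has class $\mathcal K=7\lambda-\delta_0-\sum b_i\delta_i$, with $b_i\ge5$ \cite{FP}.
\end{itemize}

\begin{proposition}
The class $\mathcal Q=128\lambda-20\delta+24\rho$ is pseudo-effective.
\end{proposition}
\begin{proof}
We may discard a subset of codimension two. Resolve the universal curve. Over the divisor of type $3$ this inserts a chain $R_1,R_2$ of rational curves. The bundles $\eta$ and $\eta^2$ extend to line bundles with classes
$$\eta_1=-\tfrac13(2R_1+R_2),\qquad\eta_2=-\tfrac13(R_1+2R_2).$$
Omitting $\pi_*$, we have $\eta_1^2=\eta_2^2=-\frac23\rho$ and $\eta_1\eta_2=-\frac13\rho$. The rank nine bundles $\mathbb E_j=\pi_*(\omega\eta_j)$ are summands of the Hodge bundle of the triple covers. So they extend to nef bundles on the whole stack. Their first Chern class is $\lambda_1=\lambda-\frac13\rho$.

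Write the evaluation sequence as
$$0\to\mathcal N\to\pi^*\mathbb E_1\to\mathcal L\otimes\mathcal I_Y\to0,\qquad\mathcal L=\omega\eta_1(-W),$$
where $Y$ has codimension two and $W$ is an effective vertical divisor. A general fibre over $\Delta_0$ has no component in the base locus, so $W$ lies over the separating boundary.

Put $\mathcal F=\bigwedge^4\mathcal N\otimes\omega\eta_2$. It has rank $70$ and slope $9=g-1$. By (ii), both $\mathcal A=\pi_*\mathcal F$ and $\mathcal A'=\pi_*(\mathcal F^*\otimes\omega)$ have rank one. Grothendieck--Riemann--Roch gives
\begin{align*}
-c_1(R\pi_*\mathcal F)&=35\lambda-\tfrac{35}4\delta-45\lambda_1+\tfrac{45}4\mathcal L^2-\tfrac{35}4(\omega+2\eta_2-\mathcal L)^2-20Y\\
&=125\lambda-20\delta+25\rho-\bigl(\tfrac{45}2\,\omega W-\tfrac52W^2+20Y\bigr).
\end{align*}
The last bracket is effective. By duality, $-c_1(R\pi_*\mathcal F)+\mathcal A+\mathcal A'$ is the class of the torsion of $R^1\pi_*\mathcal F$. Hence
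\begin{equation}\label{syz}
125\lambda-20\delta+25\rho+\mathcal A+\mathcal A'\quad\text{is effective.}
\end{equation}

The inclusion of $\mathcal N$ gives $\mathcal A\subset\bigwedge^4\mathbb E_1\otimes\mathbb E_2$. Moreover
$$\mathcal F^*\otimes\omega\otimes\det\mathbb E_1={\textstyle\bigwedge^4}\mathcal N\otimes\omega\eta_2(R_2-W).$$
We have $\pi_*(\omega\eta_2(R_2))=\mathbb E_2$, because the degree on $R_2$ is $-1$. So also $\mathcal A'\otimes\det\mathbb E_1\subset\bigwedge^4\mathbb E_1\otimes\mathbb E_2$.

Dualizing, the nef bundle $\bigwedge^5\mathbb E_1\otimes\bigwedge^8\mathbb E_2$ has non-zero maps to line bundles of classes $2\lambda_1-\mathcal A$ and $\lambda_1-\mathcal A'$. These two classes are therefore pseudo-effective. Adding them to \eqref{syz} gives $\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By (iv),
$$\tfrac1{12}\mathcal Q+\tfrac13\mathcal K=13\lambda-2\delta_0+2\rho-\sum_{i\ge1}b'_i\delta_i,\qquad b'_i\ge\tfrac{10}3.$$
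So the canonical class exceeds this class by a positive multiple of every separating boundary divisor. On irreducible curves,
$$\tfrac1{36}\mathcal Q+\tfrac49\mathcal K=\bigl(\tfrac{33}5\lambda-\delta_0+\tfrac23\rho\bigr)+\tfrac1{15}\lambda.$$
Replace a small multiple $\epsilon$ of the left hand side by the same multiple of the right hand side, using the closure of the divisor in (iii). The change along the separating boundary is absorbed by the excess just noted. Thus the canonical class is $\frac\epsilon{15}\lambda$ plus a pseudo-effective class. It is big, and we conclude by (i).
\end{proof}

\end{document}
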